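# Stability of Deligne–Lusztig $L$-packets over every local field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Parahoric Deligne–Lusztig induction attaches a packet of supercuspidal representations to a regular character of an unramified elliptic torus. We prove that these packets are stable, and match across inner forms, over every non-archimedean local field. There is no condition on the characteristic, the residue field or the depth. In characteristic zero we determine the action of Hecke operators on elliptic Deligne–Lusztig characters, for every character of the torus. This gives the Kottwitz conjecture for these packets in the form considered by Hansen–Kaletha–Weinstein.

## 1. Introduction

### 1.1. The packets

Let $F$ be a non-archimedean local field with ring of integers $\mathcal O$, uniformizer $\varpi$, absolute Galois group $\Gamma$, and residue field $\mathbb F_q$ of characteristic $p$. Let $\breve F$ be its completed maximal unramified extension, with Frobenius $\sigma$.

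Let $G$ be a connected reductive $F$-group and $T$ an unramified elliptic maximal torus. Write $W$ for the absolute Weyl group, $X=X_*(T)$ and $\varpi^\lambda=\lambda(\varpi)$. The group $\Lambda=\{\varpi^\lambda:\lambda\in X^\sigma\}$ is central, and $T(F)=\Lambda\times T(\mathcal O)$. There is a surjection of finite groups
$$A(T):=X_\Gamma/X^\sigma\longrightarrow A(G):=\pi_1(G)_\Gamma/X^\sigma,\qquad \lambda\mapsto[\lambda].$$

A basic element $b\in G(\breve F)$ defines an inner form $G_b$ with Frobenius $\mathrm{Ad}(b)\sigma$. By [Ko], basic elements modulo $\sigma$-conjugacy and $\Lambda$ are classified by $a\in A(G)$, and we write $G_a$ accordingly. For $b=\varpi^\lambda$ we write $G_\lambda$ and $\sigma_\lambda$. The group $G_\lambda$ contains $T$ and is identified with $G_{[\lambda]}$ up to rational conjugacy. The $\lambda\in A(T)$ above $a$ index the rational classes of embeddings $T\to G_a$ stably conjugate to the given one.

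Fix a smooth character $\theta$ of $T(F)$, an integer $r\ge\operatorname{depth}\theta$, and a *convex* Borel subgroup $TU$ over $\breve F$. Convexity means that both functions $n_\pm(\alpha)=\min\{i\ge1:\sigma^{\pm i}\alpha<0\}$ on positive roots satisfy $n_\pm(\alpha+\beta)\le\max(n_\pm(\alpha),n_\pm(\beta))$. Such Borel subgroups exist by a theorem of Nie–Tan–Yu (see [IN, §3]).

Let $x=x_\lambda$ be the $\sigma_\lambda$-fixed point of the reduced apartment of $T$, and put $K_\lambda=G_\lambda(F)_{x,0}$. The perfect algebraic group $\mathbb G=G(\breve F)_{x,0}/G(\breve F)_{x,r+}$ has subgroups $\mathbb T,\mathbb U$ coming from $T,U$. Put
$$\mathcal X_\lambda=\{y\in\mathbb G: y^{-1}\sigma_\lambda(y)\in\mathbb U\}.$$
The Deligne–Lusztig representation $R_\lambda(\theta)=H_c^*(\mathcal X_\lambda)[\theta]$ is the virtual representation of $K_\lambda$ with character
$$f_\lambda(k)=\frac1{|\mathbb T^\sigma|}\sum_{t\in\mathbb T^\sigma}\theta(t)\,L(y\mapsto kyt^{-1};\ \mathcal X_\lambda),\tag{1}$$
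where $L$ is the compactly supported Lefschetz number. Extend $R_\lambda(\theta)$ to $\Lambda K_\lambda$ by $\theta$, and extend $f_\lambda$ by zero to $G_\lambda(F)$. Conjugation by elements $\varpi^\nu$ shows that all this depends only on the class of $\lambda$ in $A(T)$.

Call $\theta$ *regular* if $\theta|_{T(\mathcal O)}$ has trivial stabilizer in $W^\sigma$. For regular $\theta$ and every $p$, Liu–Nie–Yu [LNY] prove that
$$\text{c-Ind}_{\Lambda K_\lambda}^{G_\lambda(F)}R_\lambda(\theta)=\varepsilon_\lambda\pi_\lambda,$$
with $\varepsilon_\lambda=\pm1$ and $\pi_\lambda$ irreducible supercuspidal. The geometric packet on $G_a$ is $\Pi_a(\theta)=\{\pi_\lambda:[\lambda]=a\}$.

More generally, call $\theta$ *cuspidal* if each $R_\lambda(\theta)$ is an integral combination of irreducible representations whose compact inductions are admissible. These inductions are then finite sums of supercuspidals, and we write $\Theta_\lambda$ for the Harish-Chandra character of $\text{c-Ind}\,R_\lambda(\theta)$.

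### 1.2. Results

**Theorem A.** *Let $F$ be any non-archimedean local field.*

1. *Let $\theta$ be cuspidal and put $S\Theta_a=\sum_{[\lambda]=a}\Theta_\lambda$. If $\gamma\in G_a(F)$ and $\gamma'\in G_{a'}(F)$ are strongly regular and stably conjugate, then $S\Theta_a(\gamma)=S\Theta_{a'}(\gamma')$.*
2. *Let $\theta$ be regular. Then the $\pi_\lambda$ with $[\lambda]=a$ are pairwise non-isomorphic, and $\varepsilon_\lambda e(G_\lambda)$ is independent of $\lambda$, where $e$ is the Kottwitz sign.*

*Thus, for regular $\theta$, the characters $e(G_a)\sum_{\pi\in\Pi_a(\theta)}\Theta_\pi$ are stable and are transfers of one another.*

Theorem A comes from an identity valid for every $\theta$. For strongly regular elliptic $\gamma\in G_\lambda(F)$, define the finite sum
$$\Phi_\lambda(\gamma)=\sum_{g\in G_\lambda(F)/\Lambda K_\lambda}f_\lambda(g^{-1}\gamma g).$$
Put $\Phi_\lambda=0$ on $G_a(F)$ for $a\ne[\lambda]$. If $\theta$ is cuspidal, the Frobenius formula gives $\Phi_\lambda=\Theta_\lambda$ on elliptic elements.

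Consider an elliptic stable class with centralizer $S$. Its rational classes $c$, in all the $G_a$ together, form a torsor under $A(S)=X_*(S)_\Gamma/X^\sigma$ (see §2). For a finite-dimensional representation $V$ of $\widehat G$ with weight multiplicities $m_V$, define the Hecke operator
$$(H_V\Phi)(c)=\sum_{\nu\in X_*(S)}m_V(\nu)\,\Phi(c+\nu).$$

**Theorem B.** *Suppose $\operatorname{char}F=0$. For every $\theta$, $\lambda$ and $V$,*
$$H_V\Phi_\lambda=\sum_{\nu\in X}m_V(\nu)\,\Phi_{\lambda-\nu}.\tag{2}$$

**Corollary C.** *Suppose $\operatorname{char}F=0$.*

1. *Let $\theta$ be arbitrary and let $\kappa\in\widehat T$ be a character of $A(T)$. On an elliptic stable class with centralizer $S$, the function $\sum_\lambda\kappa(\lambda)\Phi_\lambda$ is a combination of characters $\kappa'\in\widehat S$ of $A(S)$ that are $\widehat G$-conjugate to $\kappa$. In particular, $\sum_\lambda\Phi_\lambda$ is constant on elliptic stable classes.*

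*Now let $\theta$ be regular.*

2. *The ratio of formal degrees $d(\pi_\lambda)/d(\mathrm{St}_{G_\lambda})$ is independent of $\lambda$.*
3. *Every stable linear combination of the characters in $\Pi_a(\theta)$ is a multiple of their sum.*
4. *(Kottwitz conjecture.) Let $V_\mu$ have highest weight $\mu$, let $b\in B(G,\mu)$ be basic, and let $[\lambda]=[\mu]$. In the notation of [HKW],*
$$\mathrm{Mant}_{b,\mu}(\pi_\lambda)=\sum_{\nu\in X}m_{V_\mu}(\nu)\,\pi_{\lambda-\nu}+\mathrm{err},$$
*where $\mathrm{err}$ has no supercuspidal constituent and its character vanishes on elliptic elements.*

We do not prove the endoscopic character identities for proper endoscopic groups. As in [HKW], part 4 ignores the Weil group action.

### 1.3. Previous work

Chan and Oi [CO1] proved stability of the geometric packets for $0$-toral $\theta$ and large $q$. They assume $\operatorname{char}F=0$ and $p\ge(2+e)n$, where $e$ is the absolute ramification index and $n$ is the dimension of a faithful representation of $G$. Their proof compares the packets with Yu's construction and applies DeBacker–Spice [DS]. The comparison with Kaletha's packets [Ka] was extended to regular $\theta$ in [CO2].

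Fintzen–Kaletha–Spice [FKS] proved stability and endoscopic identities for Kaletha's packets, including ramified tori, under the same hypothesis on $F$. Depth zero was treated in [DR], [KV1] and [BV], with restrictions on $p$.

Fu [Fu] and Kazhdan–Varshavsky [KV2] proved stability and endoscopic decomposition results for Fargues–Scholze packets of elliptic parameters. These results do not identify the members of a packet. For tame $G$ and $p\nmid|W|$, Cotner–Feng [CF] computed the relevant parameters. In that range, where all supercuspidals are known, the two theories together offer another route to elliptic stability for regular $\theta$.

For small $p$ and general $G$ there is no classification of supercuspidals and no full character formula. Wildly ramified tori occur, and $\theta$ need not have a Howe factorization. Our results cover these cases. They also prove stability of Kaletha's unramified regular packets wherever the comparison of [CO2] applies, with no hypothesis on $e$ or $\operatorname{char}F$.

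### 1.4. Method

The operator $H_V$ is bounded for the elliptic inner product, and by [HKW] it preserves the lattice of virtual characters. Identity (2) is easy on very regular elements. For large $q$ these carry almost all of the norm of $\Phi_\lambda$. The difference of the two sides of (2) is then a lattice vector of norm less than one, so it vanishes.

For small $q$ we pass to the unramified extension of large prime degree $\ell$. This gives (2) modulo $\ell$ for infinitely many $\ell$. Since no bound on $e$ is needed, positive characteristic follows from close local fields.

The use of Hecke operators to detect stability is due to Fu. Norm estimates on very regular elements go back to Henniart and to [CO2]. The congruence is a form of the Glauberman correspondence; compare [Di] and the large-degree base change in [CF]. Close local fields were introduced in this setting by Kazhdan [Kz].

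## 2. Preliminaries

The Kottwitz homomorphism $G(\breve F)\to\pi_1(G)$ is injective on $\Lambda$, trivial on parahoric subgroups, and constant on stable classes. After twisting by a character of $\pi_1(G)$, **we may and do assume $\theta|_\Lambda=1$**.

### 2.1. Stable classes

Consider pairs $(\gamma,b)$ with $b$ basic and $\gamma\in G_b(F)$ strongly regular elliptic. Let $\mathcal C$ be the set of such pairs modulo
$$(\gamma,b)\sim(g^{-1}\gamma g,\ g^{-1}b\sigma(g)),\qquad g\in G(\breve F),$$
and modulo multiplication of either entry by $\Lambda$. Then $\mathcal C=\bigsqcup_a\mathcal C_a$, where $\mathcal C_a$ is the set of strongly regular elliptic classes of $G_a(F)/\Lambda$. In these terms,
$$\Phi_\lambda(\gamma,b)=\sum_{\substack{g\in G(\breve F)/\Lambda K_\lambda\\ g^{-1}b\sigma(g)\in\varpi^\lambda\Lambda}}f_\lambda(g^{-1}\gamma g).\tag{3}$$

By Steinberg's theorem, stable conjugacy of strongly regular elements is conjugacy in $G(\breve F)$. Let $S$ be the centralizer of $\gamma$ in $G_b$. The pairs with first entry $\gamma$ are the $(\gamma,sb)$ with $s\in S(\breve F)$. Hence the stable class is a torsor under $B(S)/\Lambda=A(S)$. Here we use Kottwitz's isomorphism $B(S)\cong X_*(S)_\Gamma$, normalized so that $\varpi^\lambda\mapsto\lambda$ for $T$.

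In characteristic zero, give $\mathcal C_a$ the elliptic measure
$$\int_{\mathcal C_a}\Phi=\sum_S\frac1{|N_{G_a(F)}(S)/S(F)|}\int_{S(F)/\Lambda}|D_G(s)|\,\Phi(s)\,ds.$$
The sum is over rational classes of elliptic maximal tori, $D_G$ is the Weyl discriminant, and $ds$ has total mass one.

Near any point this measure is $|D_G(s)|\,ds$, which is preserved by the isomorphisms of tori given by stable conjugacy. So the measure on $\mathcal C$ is the integral of counting measure on the stable classes. On each class, $H_V$ is a sum of $\dim V$ translations. Therefore, for every measurable union $Z$ of stable classes,
$$\|H_V\Phi\|_{L^2(Z)}\le\dim V\cdot\|\Phi\|_{L^2(Z)}.\tag{4}$$

Let $\mathcal L\subset L^2(\mathcal C)$ be the $\mathbb Z$-span of the characters of irreducible smooth representations of the groups $G_a(F)/\Lambda$.

### 2.2. Results used

Call $t\in T(\mathcal O)$ *very regular* if $\alpha(t)\not\equiv1\pmod\varpi$ for all roots $\alpha$. The next three statements hold over every $F$.

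**(VR)** [CI, Theorem 1.2]. If $\gamma\in K_\lambda$ is $G(\breve F)$-conjugate to a very regular element, then
$$f_\lambda(\gamma)=\sum_{k\in K_\lambda/T(\mathcal O),\ k^{-1}\gamma k\in T}\theta(k^{-1}\gamma k).$$
The cited theorem requires $x_\lambda$ to lie in the apartment of the connected centralizer of $\gamma$. This is automatic, because that apartment is the fixed-point set of $\gamma$ [Ti, 3.6.1].

**(Irr)** [LNY, Corollary 1.2 and Theorem 1.4]. If $U$ is convex and $\theta$ is regular, then $R_\lambda(\theta)$ is, up to sign, irreducible with irreducible supercuspidal compact induction. That paper writes $\sigma U$ for our $U$, which does not affect convexity.

**(FP)** [DL, Theorem 3.2]. If $h$ is a finite-order automorphism of a variety $\mathcal X$, with prime-to-$p$ part $h_s$ and $p$-part $h_u$, then $L(h;\mathcal X)=L(h_u;\mathcal X^{h_s})$.

The remaining statements assume $\operatorname{char}F=0$, with no condition on $p$.

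**(O)** [SS, §III.4]. The inner product is integer-valued on $\mathcal L$. If $\pi$ is irreducible supercuspidal and $\pi'$ is irreducible, then $\langle\Theta_\pi,\Theta_{\pi'}\rangle$ is $1$ for $\pi\cong\pi'$ and $0$ otherwise.

**(H)** [HKW, Theorem 6.5.2]. Let $b\in B(G,\mu)$ be basic and let $\pi$ be a finite-length representation of $G_b(F)$. Then $\mathrm{Mant}_{b,\mu}(\pi)$ is a finite-length virtual representation of $G(F)$, whose character on elliptic elements is $(-1)^{\langle2\rho,\mu\rangle}H_{V_\mu}\Theta_\pi$. Moreover $(-1)^{\langle2\rho,\mu\rangle}=e(G)e(G_b)$ [HKW, Appendix A].

Statement (H) holds for every connected reductive group, hence for every $G_a$. Projecting to the part on which $\Lambda$ acts trivially gives
$$H_V\mathcal L\subset\mathcal L\quad\text{for all }V.\tag{5}$$

**(St)** [Ar, Proposition 3.5, Theorems 6.1 and 6.2]; see [MW, Chapter XI] for an unconditional treatment. Let $\Theta$ be a combination of discrete series characters of $G_a(F)$ that is stable on elliptic elements. Then $\Theta$ is, on all strongly regular elements, the transfer of a stable elliptic virtual character of the quasi-split inner form. The latter is determined by its elliptic restriction.

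## 3. Large residue fields

This section uses only the properties (VR) and (Irr) of the functions $f_\lambda$. We will apply it in §4 to a second family with these properties.

Let $Y\subset\mathcal C$ consist of the pairs $(t,\varpi^\mu)$, where $\mu\in A(T)$ and $t$ is very regular and strongly regular. It is a union of stable classes.

For $w\in W^\sigma$ with representative $n\in N_G(T)(\breve F)$, let $w*\mu\in A(T)$ be the class of $n\varpi^\mu\sigma(n)^{-1}\in T(\breve F)$. This defines an action of $W^\sigma$, with
$$w*(\mu+\nu)=w*\mu+w\nu,\qquad (t,\varpi^\mu)\sim(wt,\varpi^{w*\mu}).$$

**Lemma 3.1.** *On $Y$ we have*
$$\Phi_\lambda(t,\varpi^\mu)=\sum_{w\in W^\sigma,\ w*\mu=\lambda}\theta(wt),\tag{6}$$
*and identity (2) holds on $Y$.*

*Proof.* A conjugate of $t$ that lies in $\Lambda K_\lambda$ lies in $K_\lambda$, by the Kottwitz homomorphism. By (3) and (VR), the left side of (6) is the sum of $\theta(g^{-1}tg)$ over the $g\in G(\breve F)/T(F)$ satisfying
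$$g^{-1}tg\in T,\qquad g^{-1}\varpi^\mu\sigma(g)\in\varpi^\lambda\Lambda.$$
Such a $g$ normalizes $T$. The class $w$ of $g^{-1}$ lies in $W^\sigma$ and satisfies $w*\mu=\lambda$.

Every such $w$ arises, by the definition of $B(T)$. It arises only once: if $s\in T(\breve F)$ and $s^{-1}\sigma(s)\in\Lambda$, then $s\in T(F)$, because $(\sigma-1)X\cap X^\sigma=0$. This proves (6).

By (6), the coefficient of $\theta(wt)$ in $(H_V\Phi_\lambda)(t,\varpi^\mu)$ is the sum of $m_V(\nu)$ over the $\nu$ with $w*\mu=\lambda-w\nu$. On the right side of (2), it is the sum over the $\nu$ with $w*\mu=\lambda-\nu$. These agree because $m_V$ is $W$-invariant. ∎

Let $\delta$ be the proportion of elements of $T(\mathcal O)$ that are not very regular.

**Proposition 3.2.** *Suppose that $\operatorname{char}F=0$, that $\theta$ is regular, and that $4(\dim V)^2|W|\delta<1$. Then (2) holds.*

*Proof.* The map $(t,\mu)\mapsto(t,\varpi^\mu)$ onto $Y$ has fibres of size $|W^\sigma|$, and $|D_G|=1$ on $Y$. Hence
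$$\|\Phi_\lambda\|^2_{L^2(Y)}=\frac1{|W^\sigma|}\int_{t\text{ very regular}}\ \sum_{\mu\in A(T)}\Bigl|\sum_{w*\mu=\lambda}\theta(wt)\Bigr|^2dt.$$
Each $w$ occurs for exactly one $\mu$, so the integrand is at most $|W^\sigma|^2$. The characters $\theta\circ w$ are distinct, so its integral over all of $T(\mathcal O)$ is $|W^\sigma|$. Thus $\|\Phi_\lambda\|^2_{L^2(Y)}\ge1-|W|\delta$.

By (Irr) and (O), $\Phi_\lambda$ lies in $\mathcal L$ and has norm one. Therefore
$$\|\Phi_\lambda\|^2_{L^2(\mathcal C\smallsetminus Y)}\le|W|\delta\quad\text{for every }\lambda.$$

Put $E=H_V\Phi_\lambda-\sum_\nu m_V(\nu)\Phi_{\lambda-\nu}$. It vanishes on $Y$ by Lemma 3.1. By (4),
$$\|E\|\le2\dim V\,\sqrt{|W|\delta}<1.$$
But $E\in\mathcal L$ by (5), so $\|E\|^2$ is an integer by (O). Hence $\|E\|=0$. Since $E$ is locally constant, $E=0$. ∎

## 4. Proof of Theorem B

Fix $V$ and a stable class in $\mathcal C$, with centralizer $S$. Choose an integer $M$ divisible by:

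- $p$ and the degrees of the splitting fields of $T$ and $S$;
- the orders of $A(T)$ and $A(S)$;
- the orders of the finite groups $\mathbb G^{\sigma_\lambda}$ for $\lambda\in A(T)$.

Let $\ell\equiv1\pmod M$ be prime, and let $F'/F$ be unramified of degree $\ell$. Objects over $F'$ carry a prime. Note that $\theta^\ell=\theta$.

### 4.1. Base change

The Galois groups of $F$ and $F'$ have the same images on $X$ and on $X_*(S)$. So $T$ and $S$ remain elliptic, and $\Lambda$, $W^\sigma$, $A(T)$, $A(S)$ and $A(G)$ are unchanged.

Put $Nb=b\,\sigma(b)\cdots\sigma^{\ell-1}(b)$. For $c=(\gamma,b)$ in our stable class, define $c'=(\gamma,Nb)\in\mathcal C'$. The Kottwitz homomorphisms are Frobenius-equivariant. So this operation induces multiplication by $\ell$, which is the identity, on $A(S)$ and $A(G)$. Thus
$$(c+\nu)'=c'+\nu,\qquad c\in\mathcal C_a\iff c'\in\mathcal C'_a.\tag{7}$$
Also $N\varpi^\lambda\in\varpi^\lambda\Lambda$. Hence the group indexed by $\lambda$ over $F'$ is the base change of $G_\lambda$, with the same point $x_\lambda$.

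We construct representations of $K'_\lambda$ by Deligne–Lusztig induction for the **$F$-group $\operatorname{Res}_{F'/F}G_\lambda$**. Over $\breve F$ this group is $G^{\mathbb Z/\ell}$, with Frobenius $(g_i)\mapsto(\sigma_\lambda g_{i-1})$. Its rational points are the tuples $(\sigma_\lambda^ig)_i$ with $g\in G_\lambda(F')$.

The torus $\operatorname{Res}_{F'/F}T$ is unramified and elliptic. The Borel subgroup $(TU)^{\mathbb Z/\ell}$ is convex, because Frobenius sends the root $(\alpha,i)$ to $(\sigma\alpha,i+1)$. The associated variety is
$$\mathcal X'_\lambda=\{(y_i)\in\mathbb G^{\mathbb Z/\ell}: y_i^{-1}\sigma_\lambda(y_{i-1})\in\mathbb U\text{ for all }i\}.$$

Let $\eta$ be a character of $T(F')/\Lambda$ of depth at most $r$. Formula (1) for $\mathcal X'_\lambda$ defines a virtual character $f'^{\,\eta}_\lambda$ of $\Lambda K'_\lambda$. Formula (3) over $F'$ then defines a function $\Phi'^{\,\eta}_\lambda$ on $\mathcal C'$.

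Statements (VR) and (Irr) for the restriction of scalars say exactly that the $f'^{\,\eta}_\lambda$ have properties (VR) and (Irr) over $F'$. So §3 applies to them, with the Hecke operators of $G_{F'}$.

### 4.2. Removing regularity

**Lemma 4.1.** *Suppose $\operatorname{char}F=0$. If $\ell$ is large enough, then the functions $\Phi'^{\,\eta}_\lambda$ satisfy (2) for every $\eta$.*

*Proof.* Let $T_0\cong T(\mathbb F_{q^\ell})$ be the prime-to-$p$ direct factor of $T(\mathcal O')$. The proportion of $T_0$ lying on a fixed proper closed subvariety tends to zero as $\ell\to\infty$. In particular, $\delta'\to0$.

An element $w\neq1$ of $W^\sigma$ fixes as many characters of $T_0$ as it fixes elements. So the proportion of characters with nontrivial stabilizer also tends to zero.

Fix $\lambda$ and a point $(\gamma,b)\in\mathcal C'$. For a character $\chi$ of $T_0$, let $E(\chi)$ be the difference of the two sides of (2) at this point, for the character $\eta\chi$. By Proposition 3.2, for large $\ell$ the function $E$ is nonzero on a proportion less than $1/|W|$ of the $\chi$.

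We claim that
$$E(\chi)=\sum_{t_0\in T_0}a(t_0)\chi(t_0),\qquad\text{with }|\operatorname{supp}a|\le|W|.$$
We may multiply $\gamma$ by an element of $\Lambda$ so that it lies in a parahoric subgroup, since otherwise every term vanishes. Let $\gamma_s$ be its prime-to-$p$ part. Then $E(\chi)$ is a fixed combination of values $f'^{\,\eta\chi}_\mu(k)$, where the elements $k\in K'_\mu$ are $G(\breve F)$-conjugate to $\gamma$.

In (1), let $t_0$ be the prime-to-$p$ part of $t$. By (FP), the term indexed by $t$ vanishes unless $k_s\,y\,t_0^{-1}=y$ for some $y$. In that case $k_s$ and $t_0$ are conjugate in $\mathbb G$. They are then conjugate in $G(\breve F)_{x,0}$, since they have finite order prime to $p$ and the kernel of reduction has a complete filtration by $\mathbb F_p$-vector spaces. So $t_0$ is conjugate to $\gamma_s$, which leaves at most $|W|$ possibilities. This proves the claim.

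A nonzero function $a$ on a finite abelian group $T_0$ satisfies $|\operatorname{supp}a|\cdot|\operatorname{supp}\widehat a|\ge|T_0|$. Here that would make $E$ nonzero on a proportion at least $1/|W|$ of the $\chi$. Hence $a=0$, and $E(1)=0$. ∎

### 4.3. The congruence

Put $\theta'=\theta\circ N_{F'/F}$, and write $f'_\lambda$ and $\Phi'_\lambda$ for the functions attached to $\theta'$. Let $\mathfrak l$ be a prime above $\ell$ in the ring of all algebraic integers. The next lemma holds in any characteristic.

**Lemma 4.2.**

1. *The function $f'_\lambda$ is $\sigma_\lambda$-invariant, and $f'_\lambda(k)\equiv f_\lambda(k)\pmod{\mathfrak l}$ for $k\in K_\lambda$.*
2. *For every $c$ in our stable class, $\Phi'_\lambda(c')\equiv\Phi_\lambda(c)\pmod{\mathfrak l}$.*

*Proof.* (1) The shift $s(y_i)=(y_{i+1})$ is an automorphism of $\mathcal X'_\lambda$ with $s^\ell=1$. Its fixed locus is $\mathcal X_\lambda$. It normalizes the actions of $K'_\lambda$ and of $\mathbb T'=\mathbb T^{\sigma^\ell}$, and induces $\sigma_\lambda$ on both groups.

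Since $\theta'$ is $s$-invariant, $H_c^*(\mathcal X'_\lambda)[\theta']$ is a virtual representation of $K'_\lambda\rtimes\langle s\rangle$. This gives the invariance.

An element $k\in K_\lambda$ commutes with $s$, and the eigenvalues of $s$ are $\equiv1\pmod{\mathfrak l}$. Hence
$$f'_\lambda(k)\equiv\operatorname{tr}(ks)=\frac1{|\mathbb T'|}\sum_{t\in\mathbb T'}\theta'(t)\,L(y\mapsto k\,s(y)\,t^{-1};\ \mathcal X'_\lambda).$$
As $\ell\nmid|\mathbb T^\sigma|$, we have $\mathbb T'=\mathbb T^\sigma\times\{u\,s(u)^{-1}:u\in\mathbb T'\}$. Changing $t$ by an element of the second factor conjugates the automorphism and preserves $\theta'(t)$. So we may average over $\mathbb T^\sigma$ instead, where $\theta'=\theta^\ell=\theta$.

For $t\in\mathbb T^\sigma$, the map $h:y\mapsto kyt^{-1}$ commutes with $s$ and has order prime to $\ell$. Applying (FP) twice gives
$$L(hs;\mathcal X'_\lambda)=L\bigl(h_u;(\mathcal X'_\lambda)^{h_ss}\bigr)=L\bigl(h_u;\mathcal X_\lambda^{h_s}\bigr)=L(h;\mathcal X_\lambda).$$
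Thus $\operatorname{tr}(ks)=f_\lambda(k)$.

(2) By (7), both sides vanish unless $c\in\mathcal C_{[\lambda]}$. So let $c=(\gamma,\varpi^\lambda)$. The group $\operatorname{Gal}(F'/F)$ permutes the terms of
$$\Phi'_\lambda(c')=\sum_{g\in G_\lambda(F')/\Lambda K'_\lambda}f'_\lambda(g^{-1}\gamma g),$$
and preserves their values. Modulo $\mathfrak l$, only the fixed cosets contribute.

If $g^{-1}\sigma_\lambda(g)\in\Lambda K'_\lambda$, the Kottwitz homomorphism shows that this element lies in $K'_\lambda$. By Lang's theorem, $gK'_\lambda$ then contains an $F$-point. So the fixed cosets are exactly $G_\lambda(F)/\Lambda K_\lambda$, and part 1 applies. ∎

*Proof of Theorem B.* The difference of the two sides of (2) at $c$ is an algebraic integer, independent of $\ell$. By (7) and Lemmas 4.1 and 4.2, it lies in a prime above $\ell$ for every large prime $\ell\equiv1\pmod M$. There are infinitely many such primes, so the difference is zero. ∎

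### 4.4. The members of a packet are distinct

**Proposition 4.3.** *Let $F$ be arbitrary and $\theta$ regular. If $\lambda\ne\mu$ in $A(T)$ and $[\lambda]=[\mu]$, then $\pi_\lambda\not\cong\pi_\mu$.*

*Proof.* Take $\ell$ as above, with $S=T$. The norm $T(\mathcal O')\to T(\mathcal O)$ is surjective, so $\theta'$ is regular. By (6), each of the two functions
$$t\mapsto\Phi'_\lambda(t,\varpi^\lambda)\pm\Phi'_\mu(t,\varpi^\lambda)$$
is given on very regular elements by a nonempty signed sum of at most $|W|$ distinct characters. Such a sum has $L^2$-norm at least one on $T(\mathcal O')$ and is bounded by $|W|$. It therefore cannot vanish on all very regular elements once $|W|^2\delta'<1$. So for large $\ell$, the irreducible representations induced from $\pm f'_\lambda$ and $\pm f'_\mu$ are not isomorphic.

Let $g\in G(\breve F)$ satisfy $g^{-1}\varpi^\lambda\sigma(g)\in\varpi^\mu\Lambda$. Put $J=K_\lambda\cap gK_\mu g^{-1}$, and define $J'$ likewise. Mackey's formula gives $\langle f'_\lambda,{}^gf'_\mu\rangle_{J'}=0$.

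Compute this inner product in the quotient of $J'$ by a small $\sigma_\lambda$-stable open normal pro-$p$ subgroup. The fixed points of $\sigma_\lambda$ in that quotient form the image $\bar J$ of $J$, whose order is prime to $\ell$. Discarding orbits of size $\ell$ and using Lemma 4.2(1), we get
$$|\bar J|\,\langle f_\lambda,{}^gf_\mu\rangle_J\equiv0\pmod{\mathfrak l}.$$
The integer $\langle f_\lambda,{}^gf_\mu\rangle_J$ is thus divisible by infinitely many primes, so it is zero. This holds for every $g$, and Mackey's formula gives $\operatorname{Hom}(\pi_\lambda,\pi_\mu)=0$. ∎

## 5. Consequences in characteristic zero

Throughout this section $\operatorname{char}F=0$.

**Proof of Corollary C(1).** By Theorem B, $\sum_\lambda\kappa(\lambda)\Phi_\lambda$ is an eigenfunction of $H_V$ with eigenvalue $\operatorname{tr}(\kappa\mid V)$. On an $A(S)$-torsor, the character $\kappa'$ has eigenvalue $\operatorname{tr}(\kappa'\mid V)$. So $\kappa'$ can occur in the Fourier expansion only if these traces agree for all $V$. This means that $\kappa'$ is conjugate to $\kappa$. ∎

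**Proof of Theorem A(1).** By the case $\kappa=1$, the characters $S\Theta_a$ are stable and match one another on elliptic elements. Every elliptic stable class of the quasi-split form transfers to every $G_a$. By (St), all the $S\Theta_a$ are therefore transfers of one stable virtual character of the quasi-split form. ∎

**Proof of Theorem A(2) and Corollary C(2).** Choose a regular $\xi\in\operatorname{Lie}T(F)$ and put $t_k=\exp(\varpi^{2k}\xi)$ for large $k$. If $[\lambda']=[\lambda]$, then $\Phi_\lambda(t_k,\varpi^{\lambda'})$ is an orbital integral of $f_\lambda/\operatorname{vol}(K_\lambda)$ over $G_\lambda(F)/\Lambda$.

By the germ expansion and its homogeneity [HC1], this is a polynomial in $q^k$ for large $k$. Its constant term comes from the trivial unipotent class. By Rogawski's formula [Ro], that term is
$$d_\lambda=\frac{(-1)^{r_\lambda}f_\lambda(1)}{\operatorname{vol}(K_\lambda)\,d(\mathrm{St}_{G_\lambda})},$$
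where $r_\lambda$ is the semisimple $F$-rank of $G_\lambda$. It does not depend on $\lambda'$.

Evaluate (2) for $V=V_\mu$ at $(t_k,\varpi^{\lambda-\mu})$ and compare constant terms:
$$\dim V\cdot d_\lambda=\sum_\nu m_V(\nu)\,d_{\lambda-\nu}.$$
This holds for all irreducible $V$. By Fourier expansion on $A(T)$, as above, $d_\lambda$ is independent of $\lambda$.

For regular $\theta$ we have $f_\lambda(1)/\operatorname{vol}(K_\lambda)=\varepsilon_\lambda d(\pi_\lambda)$. Also $e(G_\lambda)(-1)^{r_\lambda}$ is independent of $\lambda$. Taking the sign and the absolute value of $d_\lambda$ gives the two assertions. Distinctness is Proposition 4.3. ∎

**Proof of Corollary C(3).** Let $A_0=\ker(A(T)\to A(G))$, which is generated by the coroots. Take $V$ to be the adjoint representation of $\widehat G$. Its weights map to zero in $A(G)$, so $H_V$ multiplies every stable function on $\mathcal C_a$ by $\dim V$.

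Fix $\lambda$ above $a$. The span of the packet is spanned by the functions $\sum_{\nu\in A_0}\kappa(\nu)\Phi_{\lambda+\nu}$, where $\kappa$ runs over the characters of $A_0$. By Theorem B, each is an eigenfunction with eigenvalue $\sum_\nu m_V(\nu)\kappa(\nu)$. This equals $\dim V$ only for $\kappa=1$.

Finally, the signs $\varepsilon_\lambda$ are constant on the packet, and by (O) a combination of supercuspidal characters is determined by its elliptic restriction. ∎

**Proof of Corollary C(4).** For each weight $\nu$ of $V_\mu$, Theorem A(2) gives
$$\varepsilon_\lambda\varepsilon_{\lambda-\nu}=e(G_b)e(G)=(-1)^{\langle2\rho,\mu\rangle}.$$
So (H) and Theorem B show that the character of $\mathrm{err}$ vanishes on elliptic elements. By (O), every supercuspidal then has coefficient zero in $\mathrm{err}$. ∎

## 6. Positive characteristic

Let $F=\mathbb F_q((\varpi))$ and let $\theta$ be cuspidal. We deduce Theorem A from the case of the fields
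$$F_e=\mathbb Q_q(\varpi_e),\qquad\varpi_e^e=p,$$
where $\mathbb Q_q$ is the unramified extension of $\mathbb Q_p$ with residue field $\mathbb F_q$. Their rings of integers satisfy $\mathcal O_e/\varpi_e^e=\mathcal O/\varpi^e$.

### 6.1. Lifting the data

Identify $(G,T)_{\breve F}$ with a split pair $(\mathbf G,\mathbf T)$ defined over $\mathbb Z$, and let $\sigma_0$ be the split Frobenius. Then $\sigma=\mathrm{Ad}(s)\,n\,\sigma_0$, where $s\in\mathbf T_{\rm ad}(\breve F)$ and $n$ is a finite-order automorphism of $(\mathbf G,\mathbf T)$ over $\mathbb Z$. By Lang's theorem we may assume $s=\lambda_0(\varpi)$ for a cocharacter $\lambda_0$.

Replace $\varpi$ by a variable $t$. By ellipticity, $\lambda_0$ has norm zero, so the same formula is a Galois descent datum over $\mathbb Z_q[t^{\pm1}]$. The same holds for each $\sigma_\lambda$. We obtain reductive group schemes $\mathcal G_\lambda\supset\mathcal T$ over this ring. They specialize to $G_\lambda$ over $F$ and to groups $G_{\lambda,e}$ over $F_e$, with the same root data and points $x_\lambda$.

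Fix a non-principal ultrafilter on the integers $e$; "almost all" refers to it. In the ultraproduct of the $F_e$, let $\mathcal R$ be the ring of sequences whose valuations are bounded below. It is a coarsening of the henselian valuation ring given by the ultraproduct of the $\mathcal O_e$. Hence it is a henselian valuation ring, and its residue field is $F$. In particular, **$F$-points of smooth $\mathcal R$-schemes lift to $\mathcal R$**.

The identifications between the $G_\lambda$ above a fixed $a$ lift in this way. Indeed, choose representatives $\lambda,\lambda'$ that differ by a sum of coroots. The solutions of $g=\varpi^\lambda\sigma(g)\varpi^{-\lambda'}$ are the $F$-points of a $\mathcal G_\lambda$-torsor, which is defined by descent using the same formula.

Write $K=K_\lambda$ and $K(m)=G_\lambda(F)_{x,m+}$, and use a subscript $e$ for the analogues over $F_e$. We have two comparisons.

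- For fixed $m$ and large $e$, the perfect groups $G(\breve F)_{x,0}/G(\breve F)_{x,m+}$ for $F$ and $F_e$ are identified, compatibly with $\sigma_\lambda$ and with the images of $T$ and $U$.
- The group $\mathcal G_\lambda(\mathcal R)$ consists of the bounded sequences $(g_e)$. Under its surjection onto $G_\lambda(F)$, the preimages of $K$ and $K(m)$ are the ultraproducts of the $K_e$ and the $K_e(m)$.

To see these, embed $\mathbf G$ in a general linear group over $\mathbb Z$, with $\mathbf T$ diagonal. The point $x$ defines a filtered hereditary order, whose quotient at level $m+$ is the same for $\breve F$ and $\breve F_e$ when $e$ is large. Both truncated groups are the subgroup of its unit group generated by the same torus and root subgroups. Membership in $K$ or $K(m)$ is read off from the matrix entries modulo a fixed power of the uniformizer.

Consequently $\theta$ gives characters $\theta_e$, and a representation $\tau$ of $\Lambda K/\Lambda$ gives representations $\tau_e$. Under this correspondence $R_\lambda(\theta)$ becomes $R_\lambda(\theta_e)$.

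### 6.2. Comparing traces

**Lemma 6.1.** *Let $\tau$ be irreducible and suppose that $\pi=\text{c-Ind}\,\tau$ is admissible. Then $\pi_e=\text{c-Ind}\,\tau_e$ is admissible for almost all $e$.*

*Fix $m$ and $(\gamma_e)\in\mathcal G_\lambda(\mathcal R)$ with reduction $\gamma$. For almost all $e$, the uniform probability measures on $\gamma K(m)$ and $\gamma_eK_e(m)$ have the same trace on $\pi$ and $\pi_e$ respectively.*

*Proof.* The proper Jacquet modules of $\pi$ vanish. By Mackey's formula, $\tau^{K\cap N(F)}=0$ for the unipotent radical $N$ of every proper $F$-parabolic subgroup.

The same holds for almost all $\tau_e$. Otherwise, choose a counterexample $P_e$ for almost all $e$. The scheme of parabolic subgroups is proper, so the $P_e$ define a parabolic subgroup over the valuation ring $\mathcal R$. Let $N$ be the unipotent radical of its reduction. By smoothness, the points of $N(F)$ lift. So in a finite quotient through which $\tau$ factors, the image of $K_e\cap N_e(F_e)$ contains that of $K\cap N(F)$ for almost all $e$. This is a contradiction.

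There is a constant $C$, depending only on the root system, with the following property over any of our fields. If a point $y$ of the reduced building has distance more than $C(m+1)$ from $x$, then $G_{x,0}\cap N\subset G_{y,m+}$ for the radical $N$ of some proper rational parabolic.

Indeed, take a Frobenius-stable apartment containing $x$ and $y$, and simple roots for which $y-x$ is dominant. The simple roots with $\alpha(y-x)>m$ form a nonempty set. The parabolic they define depends only on $y-x$, so it is rational. Every root $\beta$ of its radical satisfies $\beta(y-x)>m$, which gives the inclusion.

It follows that averaging over $K(m)$ kills the summand $g\tau\subset\pi$ whenever $\operatorname{dist}(x,gx)>C(m+1)$. The same holds for almost all $\pi_e$, for all $m$ at once. This proves admissibility. It also shows that the trace in question is
$$\sum_{\substack{g\in G_\lambda(F)/\Lambda K\\ \operatorname{dist}(x,gx)\le C(m+1)}}\ \int_{K(m)}\operatorname{tr}\tau(g^{-1}\gamma kg)\,dk,$$
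where $\operatorname{tr}\tau$ is extended by zero, and likewise over $F_e$. The cosets have uniformly bounded representatives, and the integral is an average over a fixed finite quotient. By §6.1, the two expressions agree for almost all $e$. ∎

### 6.3. Proof of Theorem A

By Lemma 6.1, $\theta_e$ is cuspidal for almost all $e$. Let $\mathrm{ch}:\mathcal G_\lambda\to\mathcal T/W$ be the Chevalley map. Its target does not depend on $\lambda$. By §5, there is a single function $s_e$ such that
$$S\Theta_{a,e}=s_e\circ\mathrm{ch}$$
on strongly regular elements, for all $a$.

Let $\gamma_i\in G_{a_i}(F)$, for $i=1,2$, be strongly regular and stably conjugate. The map $\mathrm{ch}$ and its target are smooth on the strongly regular locus. So $\gamma_1$ and $\gamma_2$ lift to $\mathcal R$-points with the same image $z$.

Choose étale coordinates $u$ on $\mathcal T/W$ over $\mathcal R$, centred at $z$. Complete $u\circ\mathrm{ch}$ to étale coordinates $\phi_i$ centred at the lift of $\gamma_i$. These charts involve finitely many elements of $\mathcal R$, and their Jacobians at the centres are units of $\mathcal R$. The estimates in the non-archimedean inverse function theorem are therefore uniform over $F$ and almost all $F_e$.

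We can thus choose $m_0$ so that the following hold over all these fields:

- $\gamma_iK(m_0)$ consists of strongly regular elements;
- $\phi_i$ is injective on it, with Jacobian of constant absolute value;
- its image under $\mathrm{ch}$ lies in a neighbourhood of $z$, common to $i=1,2$, on which $u$ is injective.

Characters over $F$ are locally constant on the strongly regular set [HC2]. So we may also assume that $S\Theta_{a_i}$ is constant on $\gamma_iK(m_0)$.

For $k$ large, $\phi_i(\gamma_iK(m_0))$ contains the ball $(\varpi^k\mathcal O)^{\dim G}$, again uniformly. Let $\Omega_i\subset\gamma_iK(m_0)$ be the preimage of this ball, and define $\Omega_{i,e}$ likewise. For $m$ large, these sets are finite unions of cosets of $K(m)$ and $K_e(m)$, and the cosets correspond under §6.1.

Lemma 6.1 now gives, for almost all $e$,
$$S\Theta_{a_i}(\gamma_i)=\operatorname*{mean}_{\Omega_i}S\Theta_{a_i}=\operatorname*{mean}_{\Omega_{i,e}}S\Theta_{a_i,e}=\operatorname*{mean}_{(\varpi_e^k\mathcal O_e)^{\dim T}}\ s_e\circ u^{-1}.$$
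The last expression does not depend on $i$. This proves part 1.

For part 2, distinctness is Proposition 4.3. The sign $\varepsilon_\lambda$ is the sign of $f_\lambda(1)$, which is the same over $F$ and $F_e$. The scheme of parabolic subgroups is smooth and proper over $\mathcal R$. So $G_\lambda$ and almost all $G_{\lambda,e}$ have the same types of rational parabolic subgroups, and hence the same Kottwitz sign. The assertion about signs therefore follows from §5. ∎

## References

- [Ar] J. Arthur, *On local character relations*, Selecta Math. 2 (1996).
- [BV] R. Bezrukavnikov, Y. Varshavsky, *Affine Springer fibers and depth zero L-packets*, arXiv:2104.13123.
- [CF] S. Cotner, T. Feng, *Local Langlands functoriality for Yu's supercuspidals II: Fargues–Scholze's parametrization*, arXiv:2609.16387.
- [CI] C. Chan, A. Ivanov, *Cohomological representations of parahoric subgroups*, Represent. Theory 25 (2021).
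- [CO1] C. Chan, M. Oi, *Geometric L-packets of Howe-unramified toral supercuspidal representations*, arXiv, May 2021.
- [CO2] C. Chan, M. Oi, *Green functions for positive-depth Deligne–Lusztig induction*, arXiv:2506.04449.
- [Di] F. Digne, *Descente de Shintani et restriction des scalaires*, J. London Math. Soc. 59 (1999).
- [DL] P. Deligne, G. Lusztig, *Representations of reductive groups over finite fields*, Ann. of Math. 103 (1976).
- [DR] S. DeBacker, M. Reeder, *Depth-zero supercuspidal L-packets and their stability*, Ann. of Math. 169 (2009).
- [DS] S. DeBacker, L. Spice, *Stability of character sums for positive-depth, supercuspidal representations*, J. reine angew. Math. 742 (2018).
- [FKS] J. Fintzen, T. Kaletha, L. Spice, *A twisted Yu construction, Harish-Chandra characters, and endoscopy*, Duke Math. J. 172 (2023).
- [Fu] C. Fu, *Stability of elliptic Fargues–Scholze L-packets*, arXiv:2501.00652.
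- [HC1] Harish-Chandra, *Admissible invariant distributions on reductive p-adic groups*, AMS University Lecture Series 16 (1999).
- [HC2] Harish-Chandra, *A submersion principle and its applications*, Proc. Indian Acad. Sci. 90 (1981). See also G. Prasad's appendix to J. Adler, S. DeBacker, J. reine angew. Math. 575 (2004).
- [HKW] D. Hansen, T. Kaletha, J. Weinstein, *On the Kottwitz conjecture for local shtuka spaces*, Forum Math. Pi 10 (2022).
- [IN] A. Ivanov, S. Nie, *Convex elements and cohomology of deep level Deligne–Lusztig varieties*, arXiv:2503.13412.
- [Ka] T. Kaletha, *Regular supercuspidal representations*, J. Amer. Math. Soc. 32 (2019).
- [Ko] R. Kottwitz, *Isocrystals with additional structure* I, II, Compositio Math. 56 (1985), 109 (1997); *B(G) for all local and global fields*, arXiv:1401.5728.
- [KV1] D. Kazhdan, Y. Varshavsky, *Endoscopic decomposition of certain depth zero representations*, Progr. Math. 243 (2006).
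- [KV2] D. Kazhdan, Y. Varshavsky, *Endoscopic decomposition of elliptic Fargues–Scholze L-packets*, arXiv:2503.00621.
- [Kz] D. Kazhdan, *Representations of groups over close local fields*, J. Analyse Math. 47 (1986).
- [LNY] B. Liu, S. Nie, Z. Yu, *Deep level Deligne–Lusztig representations of convex type*, arXiv:2611.39676.
- [MW] C. Mœglin, J.-L. Waldspurger, *Stabilisation de la formule des traces tordue*, Progr. Math. 316–317 (2016).
- [Ro] J. Rogawski, *An application of the building to orbital integrals*, Compositio Math. 42 (1981).
- [SS] P. Schneider, U. Stuhler, *Representation theory and sheaves on the Bruhat–Tits building*, Publ. Math. IHÉS 85 (1997).
- [Ti] J. Tits, *Reductive groups over local fields*, Proc. Sympos. Pure Math. 33, Part 1 (1979).
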